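\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\mbar}{\overline{\mathfrak{m}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\cost}{cost}

\title[Compactifications with arbitrary singularities]{On modular compactifications of $\M_g$ with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

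\begin{document}

\begin{abstract}
We study the modular compactifications of $\M_g$ over $\C$, with no hypothesis on their singularities or rational components. Call a compactification tame if no point of any of its curves accounts for more than one unit of genus. For $g=3$ and all $g\geq5$, we prove that every modular compactification agrees with a unique tame one on a dense open subset of each stratum of the latter, and we classify the tame ones by finite tropical data. In these genera no modular compactification contains a singularity of genus two, such as the ramphoid cusp, and $\Delta_1$ is the only boundary divisor that can be lost. We also show that $\M_3$ has exactly three modular compactifications.
\end{abstract}

\maketitle

\section{Introduction}

Smyth \cite{Smy13} turned the search for alternatives to the Deligne--Mumford space into a classification problem: find all proper open substacks of the stack of smoothable reduced curves. He solved it for the \emph{stable} compactifications, in which every rational component has at least three special points. Without markings these are very restricted, and none contains a singularity of genus two or more. With markings, dropping stability is known to produce many new spaces \cite{Smy11,Bat22,BKN23,BB22}. One may hope that the same freedom admits worse singularities in the unmarked case.

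This paper treats the unmarked problem without assuming that curves are stable, semistable or Gorenstein. The answer can be summarized as follows.

\medskip
\noindent\textit{A modular compactification of $\M_g$ can alter a general degeneration only by collapsing pieces that carry at most one unit of genus each.}
\medskip

More precisely, we define finite combinatorial objects $S$, called complete systems, and modular compactifications $\Mbar_g(S)$. For $g\geq3$ and $g\neq4$, we prove that every modular compactification $\X$ contains a dense open subset of each stratum of exactly one $\Mbar_g(S)$. Moreover $\X=\Mbar_g(S)$ unless $\X$ contains a singularity of genus at least three. Such singularities can only be limits of special degenerations, and we do not decide whether they ever occur.

The main difficulty is that an arbitrary limit may contain rational components with a single special point, which the tropicalization does not see. We bound their number and use curves with $4(g-1)$ automorphisms to determine two limits in $\X$. We then move through the tropical moduli space one wall at a time.

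\subsection{Relation to other work}

The closest earlier results are \cite[Theorem 1.9 and Corollary 1.15]{Smy13}, quoted above. The idea of obstructing a stability condition with a symmetric ring of elliptic bridges comes from the proof of that corollary. Beyond the stable case, the Gorenstein compactifications of $\M_{1,n}$ were classified by Bozlee, Kuo and Neff \cite{BKN23}, then by Blankers and Bozlee \cite{BB22} with colliding markings, and by Battistella, Di Lorenzo and Pernice \cite{BDP26} for good moduli spaces. We follow \cite{BKN23,BB22} in stratifying by combinatorial type and describing limits by tropical data. The role of the distance from the core goes back to \cite{Smy11,RSW19}, and non-Gorenstein curves of genus one are studied in \cite{Pol16}.

Rosaries of tacnodes appear in the work of Hassett and Hyeon \cite{HH13}. Codogni, Tasin and Viviani \cite{CTV23} construct partial versions of the flip found there. Those that are Deligne--Mumford and have separating tacnodes but no others are tame compactifications that are not stable. If infinite automorphism groups are allowed, ramphoid cusps and $A_5$ singularities do occur in stacks with proper good moduli spaces \cite{GMP26}. Our results show that for $g\geq5$ this relaxation is unavoidable, whichever other singularities one admits.

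The term ``dangling'' is from \cite{AFS16}. We also use Pinkham's degeneration to a cone \cite{Pin74}, pinching \cite{Fer03}, the monomial valuations of \cite{ACP15}, and Caporaso's method of linking trivalent graphs through Hamiltonian ones \cite{Cap12}.

\subsection{Future directions}

The first remaining question is whether $\Mbar_g(S)$ can be modified along a special locus by introducing singularities of high genus. The second is genus four, which behaves differently (Remark \ref{rem:four}). It would also be interesting to treat positive characteristic, and to apply the wall crossing of Section \ref{sec:walls} to marked curves.

\section{Main definitions and theorem statements}

Throughout, $g\geq3$. A \emph{curve} is reduced, connected and projective over an algebraically closed field $k\supseteq\C$. Let $\V_g$ be the closure of $\M_g$ in the stack of curves of arithmetic genus $g$.

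\begin{definition}[cf.\ {\cite[Definition 1.1]{Smy13}}]
A \emph{modular compactification} of $\M_g$ is a nonempty open substack $\X\subseteq\V_g$ that is proper over $\C$.
\end{definition}

The curves of $\X$ have finite automorphism groups, so they have no nonzero vector fields. By a \emph{component} of a curve we mean a component of its normalization. Its \emph{special points} are those lying over singular points. A rational component is \emph{dangling} if it has one special point and \emph{bivalent} if it has two. All other components are \emph{stable}.

\subsection{Tame curves and their types}

\begin{definition}
Let $x\in C$ have $m$ branches, and suppose that the normalization of $C$ at $x$ has $\pi$ connected components. The \emph{genus} and the \emph{cost} of $x$ are
\[
g(x)=\delta(x)-m+1,\qquad \cost(x)=g(x)+m-\pi .
\]
The cost is the drop in $h^1(\OO_C)$ caused by normalizing $x$. A curve is \emph{tame} if all its points have cost at most one. A modular compactification is \emph{tame} if all its curves are.
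\end{definition}

We write $\OO_x$ for the complete local ring and $t_i$ for a coordinate on the $i$th branch. The \emph{transversal union} $x_1\vee x_2$ has ring $\OO_{x_1}\times_k\OO_{x_2}$, and a \emph{line} is a smooth germ. The points of genus zero, called \emph{rational}, are the transversal unions of lines. Their maximal ideal is $\mbar=\bigoplus t_ik[[t_i]]$. In general $\m_x$ has codimension $g(x)$ in $\mbar$. A point of genus one, called \emph{elliptic}, is therefore defined by one condition
\begin{equation}\label{eq:ell}
\textstyle\sum_i a_if_i'(0)=0 .
\end{equation}
A branch with $a_i\neq0$ is \emph{active}. With one, two or three active branches, we get the transversal union of some lines with a cusp, a tacnode or a planar triple point.

\begin{definition}
Let $C$ have only rational and elliptic singularities. Its \emph{type} is the bipartite graph with a vertex for each component and each singular point, labelled by genus, and an edge for each branch, labelled active or inactive. The \emph{stratum} $\W_\tau$ is the locus of curves of type $\tau$.

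A type is \emph{admissible} if all costs are at most one, no component is dangling, and every bivalent component is joined to a stable component by a path of active edges.
\end{definition}

A curve of type $\tau$ is given by a pointed normalization and the coefficients in \eqref{eq:ell}, so $\W_\tau$ is constructible and irreducible. A vector field on the normalization that vanishes at the special points descends if and only if, at each elliptic point, it has the same derivative on all active branches. Hence the admissible types are the types of the tame curves with finite automorphism group. There are finitely many in each genus.

\begin{definition}
Let $x\in C$ be rational or elliptic, with $m$ branches. Let $T$ be a curve of genus $g(x)$ with distinct smooth points $p_1,\dots,p_m$, at least one on each component. If $g(x)=1$, require $p_i$ to lie on the core of $T$ (its minimal subcurve of genus one) whenever the $i$th branch is active. Normalize $C$ at $x$, glue the $i$th branch to $p_i$, and smooth these $m$ nodes. The type of the result is said to be obtained from that of $C$ by \emph{substitution}.
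\end{definition}

\subsection{Moduli spaces from tropical data}

A \emph{tropical curve} $\Gamma$ is a stable weighted graph of genus $g$ with positive rational edge lengths. Let $V\subset\Gamma$ be a nonempty finite set of rational points. The connected components of $\Gamma-V$ are its \emph{regions}. If all regions have genus at most one, we define a type $\tau(\Gamma,V)$. Its components are the points of $V$, its singular points are the regions, and its branches are the ends of the regions. In a region of genus one, the active ends are those nearest to the core.

\begin{definition}
A \emph{complete system} is a set $S$ of admissible types of genus $g$ such that
\begin{enumerate}
\item[(S1)] $S$ is closed under substitution;
\item[(S2)] for each tropical curve $\Gamma$ there is exactly one $V\subset\Gamma$ with $\tau(\Gamma,V)\in S$.
\end{enumerate}
We put $\Mbar_g(S)=\bigcup_{\tau\in S}\W_\tau$.
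\end{definition}

Both conditions are finite. The second concerns finitely many linear inequalities in the edge lengths.

\begin{theorem}\label{thm:tame}
The assignment $S\mapsto\Mbar_g(S)$ is a bijection from complete systems to tame modular compactifications of $\M_g$.
\end{theorem}

\subsection{Arbitrary compactifications}

\begin{theorem}\label{thm:exclusion}
Let $g\neq4$, and let $x$ be a point of a curve in any modular compactification of $\M_g$. Then either $\cost(x)\leq1$ or $g(x)\geq3$. If $g(x)=3$, no dangling component passes through $x$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $g\neq4$, let $\X$ be any modular compactification of $\M_g$, and let $S(\X)$ be the set of types of the tame curves in $\X$. Then $S(\X)$ is a complete system. It is the only complete system $S$ such that $\X$ contains a dense open subset of every stratum of $\Mbar_g(S)$. We have $\X=\Mbar_g(S(\X))$ if and only if no curve of $\X$ has a singularity of genus at least three.
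\end{theorem}

\begin{corollary}\label{cor:general}
Let $g\neq4$. Every modular compactification of $\M_g$ contains the general stable curve with any given dual graph that has no separating edge, and the general curve of $\Delta_i$ for $2\leq i\leq g/2$. Its only planar singularities are nodes, cusps, tacnodes and ordinary triple points.
\end{corollary}

\begin{corollary}\label{cor:three}
There are exactly three modular compactifications of $\M_3$: the Deligne--Mumford space, Schubert's pseudostable space \cite{Sch91}, and the space of \cite{Smy13} in which a rational component joining three tails of genus one is contracted to a triple point.
\end{corollary}

\begin{remark}\label{rem:four}
Genus four is a true exception. The stack $\Mbar_4^{\{\mathrm{irr}\}+}$ of \cite{CTV23} has a proper good moduli space, and it contains nonseparating tacnodes in place of nonseparating elliptic chains. Its stabilizers are finite. Indeed, in genus four a rosary attached at nodes either is such a chain or has one as its complement, and the closed rosary has odd length. This remark is not used below.
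\end{remark}

\section{Background on deformations and models}

Deformations of the singularities of a curve can be prescribed independently, since there are no local-to-global obstructions. We say that $C$ \emph{deforms to} $C'$ if $C$ lies in the closure of $C'$ in the stack of curves. If $C\in\X$ and the singularities of $C'$ are smoothable, then $C'\in\X$.

\begin{lemma}\label{lem:cone}
Let $T$ be a curve of genus $h$ with distinct smooth points $p_1,\dots,p_m$ meeting every component, and let $s_i\in\{1,2\}$. Then $T-\{p_i\}$ is the general fiber of a deformation of a singularity of genus $h$ with $m$ branches, whose functions satisfy
\[
\textstyle\sum_{s_i=1}\eta(p_i)f_i'(0)=0\qquad\text{for all }\eta\in H^0(\omega_T).
\]
Each point of $T-\{p_i\}$ extends to a section through this singularity.
\end{lemma}

\begin{proof}
Take the Rees algebra of the filtration $F_d=H^0(T,\OO(\sum\lfloor d/s_i\rfloor p_i))$. Leading terms embed the associated graded ring in $k\oplus\bigoplus t_ik[t_i]$, where $\deg t_i=s_i$. The codimension is $h$ by Riemann--Roch, and the residue theorem for $F_1$ gives the relations. Evaluation at a point defines the section.
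\end{proof}

\begin{lemma}\label{lem:subst}
Let $C$ have only rational and elliptic singularities. The types of the curves to which $C$ deforms are exactly those obtained from its type by substitutions. In particular $C$ is smoothable, and every deformation of a tame curve is tame.
\end{lemma}

\begin{proof}
Given a substitution at $x$, apply Lemma \ref{lem:cone} with $s_i=1$ exactly on the active branches. When $T$ has genus one, the generator of $H^0(\omega_T)$ is nonzero exactly on the core. So the singularity obtained is $x$, and the substitution is realized.

Conversely, let $T_0$ consist of $m$ copies of $\PP^1$ meeting in the singularity $x$, each marked at infinity. Any deformation of $x$ extends to one of $T_0$. On the nearby fiber $T$ the marked divisor is still ample. If $g(x)=1$, the generator of $H^0(\omega_T)$ is still nonzero at the active markings. So the deformation substitutes $T$.

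Normalizing all the singular points that come from $T$ lowers $h^1(\OO)$ by at most $\cost(x)$. This gives the last assertion.
\end{proof}

Let $R=k[[t]]$. We make finite base changes without comment. A \emph{model} of a curve $D$ over $k((t))$ is a flat proper family $\D$ over $R$ with generic fiber $D$ and reduced special fiber $C_0$. The generic points of $C_0$ are points of the Berkovich spaces of the components of $D$. We call them the \emph{kept points}. We use three standard facts.
\begin{enumerate}
\item The surface $\D$ is Cohen--Macaulay. So a function, derivation or dualizing form on the generic fiber extends as soon as it is bounded at the kept points.
\item The module $H^0(\omega_{\D/R})$ is free and surjects onto $H^0(\omega_{C_0})$. The latter surjects onto the sum over all $x$ of $\omega_{C_0,x}$ modulo forms with simple poles, which is dual to $\bigoplus_x\mbar/\m_x$ under the residue pairing \cite[Chapter IV]{Ser88}.
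\item If $D$ is smooth, each nonempty set of components of a semistable model is kept by a unique model, and all models arise this way. A connected contracted subcurve becomes a point of the same genus, with a branch for each node joining it to the rest \cite[Proposition 2.6, Lemma 2.7]{Smy13}. The models without dangling components correspond to the finite sets $V$ in the tropicalization $\Gamma$ of $D$.
\end{enumerate}

Let $G$ be a trivalent graph of genus $g$ without weights. The stable curve with dual graph $G$ has versal base $A_G=\C[[q_e:e\in E(G)]]$, where $q_e$ smooths the node $e$. A point $\ell$ of $\sigma_G=\mathbb{Q}_{\geq0}^{E(G)}$ defines a tropical curve $\Gamma$, and every tropical curve arises this way. Substitute $q_e=u_et^{\ell_e}$ whenever $\ell_e>0$, with the $u_e$ algebraically independent over $\C[[q_e:\ell_e=0]]$. We call the resulting smooth curve a \emph{general curve over $\Gamma$}.

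\begin{lemma}\label{lem:general}
Let $D$ be smooth with tropicalization $\Gamma$, and suppose that the regions of $V\subset\Gamma$ have genus at most one. Then the model that keeps $V$ has special fiber of type $\tau(\Gamma,V)$. If $D$ is general over $\Gamma$, this fiber is the generic curve of its type.
\end{lemma}

\begin{proof}
We must find the coefficients \eqref{eq:ell} at an elliptic point $x$. Consider the semistable model that keeps $V$ and the vertices of $\Gamma$, with nodes $uv=q_e$. Transplant the deformation of $x$ to the genus one curve $T_0$ of the previous proof. This does not change the formal neighborhood of the preimage of $x$ in the semistable model.

Let $\eta$ be a differential on the new family that generates $\omega$ along the core. It has no zeros on the generic fiber. Hence on each component outside the core, its leading term has a double pole at the node toward the core and no other zero or pole. Across a node we have $du=-q_e\,dv/v^2$. So the leading term of $\eta$ on the $i$th branch is
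\[
\Big(\prod_e q_e\Big)\,\gamma_i\,\frac{dt_i}{t_i^2},
\]
where $e$ runs over the path from the core, and $\gamma_i\neq0$ depends only on the semistable special fiber and the coordinates at its nodes. Dividing by the least power of $t$ that occurs gives the dualizing form $\sum a_i\,dt_i/t_i^2$ at $x$. So the active branches are those nearest to the core.

Suppose that $D$ is general. Then the pointed components of the semistable fiber are generic. The leading coefficients of the $q_e$ are algebraically independent over the field of definition of that fiber, after rescaling the coordinates on bivalent components generically. The path to each active end finishes with an edge that no other such path uses. So the ratios of the $a_i$ are generic as well.
\end{proof}

Fix a modular compactification $\X$. For $\ell\in\sigma_G$, let $z(\ell)\in\X$ be the limit of the corresponding general curve.

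\begin{lemma}\label{lem:fan}
There is a finite rational fan subdividing $\sigma_G$ such that $z$ is constant on the relative interior of each cone, and $z(\sigma)$ is a specialization of $z(\sigma')$ whenever $\sigma'$ is a face of $\sigma$.
\end{lemma}

\begin{proof}
By Chow's lemma, some projective variety $Y\subset\PP^N$ maps birationally onto the coarse space of $\X$. The rational map from $\operatorname{Spec}A_G$ to $Y$ is given by power series $f_0,\dots,f_N$. Take the normal fan of their common Newton polyhedron. The limit in $Y$ is defined by the homogeneous relations among the parts of the $f_i$ supported on the face where $\ell$ is minimal. These relations persist on passing to a smaller face.
\end{proof}

\section{Singularities of higher genus}

\subsection{Dangling components}

Let $c_i$ be the conductor exponent of the $i$th branch of $x$, that is, the least integer with $t_i^{c_i}k[[t_i]]\subset\OO_x$.

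\begin{lemma}\label{lem:dangling}
Let $x$ have genus $h$. Let $B$ be a nonempty set of branches such that no nonzero field $\sum_{i\in B}b_it_i^2\partial_{t_i}$ preserves $\OO_x$. Then $c_i\geq3$ for $i\in B$, and $2|B|\leq3h-3$.

This applies to the dangling components through a point of a curve with finite automorphism group.
\end{lemma}

\begin{proof}
If $c_i\leq2$, then $t_i^2\partial_{t_i}$ takes values in the conductor. So $c_i\geq3$ on $B$.

Let $B_3\subseteq B$ be the set where $c_i=3$, and let $J=\bigoplus t_i^{\max(c_i-1,1)}k[[t_i]]$. As $J\not\subset\OO_x$, the space $\m_x+J$ has codimension at most $h-1$ in $\mbar$. If $|B_3|\geq h$, some $\phi\in\m_x$ is therefore congruent modulo $J$ to a nonzero sum $\sum_{B_3}b_it_i$. For $f\in\m_x$ we then have $\sum b_it_i^2f_i'\equiv\phi f$ modulo the conductor, contrary to the hypothesis. So $|B_3|\leq h-1$.

Branches with $c_i=1$ are transversal lines, and deleting them changes neither $h$ nor the other exponents. The inequality $\sum c_i\leq2\delta$ of \cite[IV.11]{Ser88} now gives
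\begin{equation}\label{eq:serre}
\textstyle\sum_i\max(c_i-2,0)\leq2h-2 .
\end{equation}
Thus $2|B|-|B_3|\leq2h-2$, and the bound follows. For the last assertion, take $t_i$ to be a global coordinate on the dangling component.
\end{proof}

If $P$ is a rational component of a curve over $k((t))$ with at least two special points, its \emph{tree} is the convex hull of those points in the Berkovich line.

\begin{lemma}\label{lem:zeros}
Let $P\subset D$ be such a component, and let $\D$ be a model whose special fiber has finite automorphism group. Each kept point of $P$ off the tree is the boundary of a closed disc and gives a dangling component. A general section of $\omega_{\D/R}$ has $c_i-2\geq1$ zeros in that disc.
\end{lemma}

\begin{proof}
The disc contains no special point. If it contained other kept points, an innermost one would dangle at a rational point, contradicting Lemma \ref{lem:dangling}. By fact (2), a general section reduces on the dangling component to a form whose only pole has order $c_i$. Its $c_i-2$ zeros are smooth points of $C_0$, so they lift to the disc.
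\end{proof}

\subsection{Forbidden curves}

\begin{definition}
A curve is \emph{forbidden} if it deforms to an irreducible curve whose only singularity is a tacnode or a rational triple point.
\end{definition}

Let $\theta\colon\m_y/\m_y^2\to k$ be a nonzero tangent vector to a singularity $y$, with kernel $I\subset\m_y$. The \emph{pinch} $y/\theta$ has ring $k\oplus I$. Its genus is $g(y)+1$ and its cotangent space is $I/I^2$. By Nakayama's lemma, every singularity is obtained from its seminormalization by repeated pinching. Given a deformation of $y$ with a section along which the embedding dimension is constant, $\theta$ extends along the section, and we obtain a deformation of $y/\theta$.

\begin{lemma}\label{lem:forbidden}
Let $x\in C$, and suppose that the other singularities of $C$ are smoothable. Then $C$ is forbidden in each of the following cases:
\begin{enumerate}
\item[(a)] $g(x)\leq1$ and $\cost(x)\geq2$;
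\item[(b)] $g(x)=2$;
\item[(c)] $g(x)=3$ and some $c_i\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Smooth the other singularities. If $g(x)=1$, some branch $i$ lies on the same component as another branch. Substitute two copies of $\PP^1$ meeting in a tacnode, with $p_i$ alone on one of them. If $g(x)=0$, there are two branches $i,j$ such that every component has a branch different from both. Substitute three copies of $\PP^1$ meeting in a rational point, with $p_i$ and $p_j$ alone on two of them. In both cases the result is irreducible.

(b) Write $x=y/\theta$ with $y$ elliptic. Suppose that $y$ has at most two active branches. Then it is the transversal union of some lines with the plane curve
\[
F=v^2-u^j=0,\qquad j=3\text{ or }4 .
\]
Deform $F$ to $F+\epsilon u^2$, keeping the lines attached at the origin. The plane curve acquires a node whose branches lie on one component. So $x$ deforms to an elliptic point of cost at least two, and (a) applies.

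If $y$ has at least three active branches, then $\m_y^2=\mbar^2$. So $x$ is defined by two linear conditions on the $f_i'(0)$. Deform these to general conditions. Let $T$ be $\PP^1$ with $0,1,\infty$ glued to a rational point. It has genus two and its canonical map has degree one. After changing basis and rescaling the $t_i$, any two conditions whose coefficient vectors in $k^2$ are pairwise independent are thus among those of Lemma \ref{lem:cone} for $T$, with all $s_i=1$. Hence $x$ deforms to the triple point of $T$, and (a) applies.

(c) Write $x=x'/\theta$ with $g(x')=2$.

\emph{Case 1: the functions of $x'$ satisfy a relation \eqref{eq:ell} with one or two terms.} Choose one with a single term if possible. It defines an elliptic point $y$ with an equation $F$ as above, and $x'=y/\theta'$. Let $I=\ker\theta'$. We find a quadratic form $q$ such that $F+\epsilon q$ has a node and the length of $\OO_y/I^2$ is independent of $\epsilon$. Then $x'$ deforms to an elliptic point with the same embedding dimension. So $x$ deforms to a point of genus two and some planar points, and (b) applies.

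Let $w_i$ be the coordinates on the lines, and let $\lambda$ be a nonzero linear form in $u,v$ that kills $\theta'$.
\begin{itemize}
\item If some $\theta'(w_i)\neq0$, take $q=\lambda\mu$ with $\mu$ a general linear form in $u,v$. Since $uw_i=vw_i=0$, we can write $q=\lambda(\mu-cw_i)$ with both factors in $I$.
\item If all $\theta'(w_i)=0$ and $\lambda$ is not a multiple of $v$, take $q=\lambda^2$.
\item Otherwise $I=(v,u^2,w_i)$. Then $j=3$, since for $j=4$ there would be a one-term relation. Take $q=uv$. Modulo the square of $(v,u^2,w_i)$ and the other equations, $F+\epsilon q$ is nonzero and is killed by the maximal ideal, for every $\epsilon$.
\end{itemize}

\emph{Case 2: there is no such relation.} As in (b), $x'$ is defined by a two-dimensional space $\Lambda$ of conditions on the $f_i'(0)$. Its branches are smooth with distinct tangents. So $\theta$ kills $\mbar^3$, and on $\mbar^2$ it takes $\sum\alpha_it_i^2$ to $\sum b_i\alpha_i$ for some constants $b_i$. Let $\Sigma=\{i:b_i\neq0\}$. It is nonempty by hypothesis, and $|\Sigma|\leq4$ by \eqref{eq:serre}.

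For $\phi\in\m_{x'}$, the condition $\sum b_i\phi_i'(0)f_i'(0)=0$ belongs to $\Lambda$, since $\theta(\phi f)=0$. Every nonzero member of $\Lambda$ has at least three terms, so $|\Sigma|\geq3$. The tangents are distinct, so these conditions span $\Lambda$. It follows that $|\Sigma|=4$ and that the four coefficient vectors are pairwise independent.

Thus $x'$ is the transversal union of some lines with a four-branch singularity that deforms to $T$ as in (b). The latter singularity has two generators of degree one and $4-3=1$ generator of degree two. So its embedding dimension equals that of the triple point of $T$. Hence $x$ deforms to an elliptic point with three branches on one component, and (a) applies.
\end{proof}

\subsection{Removing part of a singularity}

Let $x_1$ be a singularity formed from some of the branches of $x$, such that restriction maps $\OO_x$ into $\OO_{x_1}$. Let $I\subset\OO_{x_1}$ be an ideal of colength one or two whose extension by zero lies in $\OO_x$. We say that $x_1$ is \emph{attached along} $Z=\operatorname{Spec}\OO_{x_1}/I$. It is \emph{removable} if it has a deformation, trivial on $Z$, whose general fiber has smoothable singularities and is smooth along $Z$.

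\begin{lemma}\label{lem:remove}
If $x_1$ is removable, then $x$ deforms to smoothable singularities together with a point $x^\circ$ of genus $g(x)-g(x_1)$, in which a line takes the place of $x_1$. The other branches keep their conductor exponents. A vector field supported on them preserves $\OO_{x^\circ}$ if and only if it preserves $\OO_x$.

A transversal union of plane curve singularities is always removable.
\end{lemma}

\begin{proof}
Let $B=\OO_x/I$, so that $\OO_x=\OO_{x_1}\times_{\OO_Z}B$. Deforming the first factor gives a flat deformation, and $\OO_{x^\circ}=k[[s]]\times_{\OO_Z}B$. The following data depend only on $B\to\OO_Z$: the difference $\delta(x)-\delta(x_1)$, the restriction of $\OO_x$ to the other branches, and the ideal of functions supported on them. This proves the first paragraph.

For the last assertion, view $Z$ as a tangent vector, possibly zero. Add to the equation of each summand a multiple of a nonzero linear form that kills the corresponding component of this vector. The point becomes a transversal union of lines. Now treat two lines at a time in the same way.
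\end{proof}

\section{Symmetric degenerations}

Fix a modular compactification $\X$, and put $n=g-1$.

\subsection{Prisms and necklaces}

Take copies $P_{j,\varepsilon}$ of $\PP^1$ with coordinate $z$, for $j\in\mathbb{Z}/n$ and $\varepsilon=\pm$. We build two stable curves of genus $g$, each with a group $\Pi$ of $4n$ automorphisms.
\begin{itemize}
\item The \emph{prism}. Glue $1\in P_{j,\varepsilon}$ to $-1\in P_{j+1,\varepsilon}$, and $\infty\in P_{j,+}$ to $\infty\in P_{j,-}$. The group is generated by $j\mapsto j+1$, by $\varepsilon\mapsto-\varepsilon$, and by $(j,z)\mapsto(-j,-z)$.
\item The \emph{necklace}. Glue $\pm1\in P_{j,+}$ to $\pm1\in P_{j,-}$, and $\infty\in P_{j,+}$ to $\infty\in P_{j+1,-}$. The group is generated by $j\mapsto j+1$, by $(j,\varepsilon)\mapsto(-j,-\varepsilon)$, and by $z\mapsto-z$.
\end{itemize}
We call the nodes at $\pm1$ the $a$-edges and those at $\infty$ the $b$-edges. A \emph{closed rosary} is a ring of $n$ bivalent components joined by tacnodes.

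\begin{proposition}\label{prop:seed}
The prism belongs to $\X$. So does the necklace, unless $n$ is odd and $\X$ contains a closed rosary.
\end{proposition}

\begin{proof}
The group $\Pi$ is transitive on vertices, on $a$-edges and on $b$-edges, with stabilizers $\mathbb{Z}/2$, $\mathbb{Z}/2$ and $(\mathbb{Z}/2)^2$. The stabilizer of a node is generated by involutions that exchange its branches or negate both. These fix the smoothing parameter, so there is an equivariant smoothing. Let $\Gamma$ be its tropicalization and $C_0$ its limit in $\X$. Since $\X$ is separated, the set of kept points is $\Pi$-invariant.

Suppose that $C_0$ has a dangling component. After an invariant subdivision of the edges of $\Gamma$, it lies over a smooth point of the corresponding semistable fiber. Its stabilizer fixes that point, so it is cyclic. It also preserves a vertex or an edge, so it has order at most two. Hence $C_0$ has at least $2n$ dangling components. But Lemma \ref{lem:dangling}, summed over the singular points, allows at most $3n/2$. So the kept points form a subset $V\subset\Gamma$.

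If $V$ contains a vertex, it contains all of them. Then $C_0$ is nodal, and so it is the stable limit.

Otherwise all components of $C_0$ are bivalent. If $V$ meets the $a$-edges, all singularities are rational and each component can be rescaled. So $V$ lies on the $b$-edges, and each cycle of $a$-edges becomes an elliptic point with all branches active. If a $b$-edge has two kept points, the components through one elliptic point end in nodes and can be rescaled together. So $V$ is the set of midpoints of the $b$-edges.

Form the graph whose vertices are the elliptic points and whose edges are the components. If it is bipartite, there is a vector field with derivative $1$ at the points of one class and $-1$ at the others. It is bipartite for the prism, and for the necklace with $n$ even. In the remaining case $C_0$ is a closed rosary.
\end{proof}

\subsection{Closed rosaries}

\begin{proposition}\label{prop:rosary}
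If $n\geq5$, then $\X$ contains no closed rosary.
\end{proposition}

\begin{proof}
Suppose that it does. Deform all but two adjacent tacnodes to pairs of nodes. Then $\X$ contains the generic curve $D$ of the resulting type, which we describe over $k((t))$, where $k$ is the algebraic closure of $\C(s_2,\dots,s_{n-2})$.

The curve $D$ is a ring of components $P_j$, $j\in\mathbb{Z}/n$, each with a coordinate $z$. Consecutive components are joined by a \emph{link}, which is a tacnode or a pair of nodes. For $2\leq j\leq n-2$, the links on $P_j$ are at $\pm1$ and $\pm s_j$. On $P_{\pm1}$ they are at $0$ and $\pm1$. On $P_0$ put $w=t^2/z$. The tacnode $y$ identifies $z$ on $P_0$ with $z$ on $P_1$ to first order. The tacnode $y'$ does the same for $w$ on $P_0$ and $z$ on $P_{-1}$.

Let $\D$ be the model with special fiber $C_0\in\X$, and let $V_j$ be the set of kept points on $P_j$. Since $\X$ is separated over $\C$, the following automorphisms extend to $\D$:
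\begin{itemize}
\item the involution $\iota\colon z\mapsto-z$ on all components;
\item the reflection of the ring, which exchanges $z$ with $w$ on $P_0$ and $s_j$ with $s_{n-j}$;
\item the map $\gamma$ given by $z\mapsto1/z$ on $P_2$ and $s_2\mapsto1/s_2$.
\end{itemize}
We will produce a nonzero vector field on $C_0$.

The sheaf $\omega_D$ has degree two on each component. Its $\iota$-anti-invariant sections have a basis $\eta_\alpha$ indexed by the links. The form $\eta_\alpha$ is supported on the two components through $\alpha$, where it has poles at $\alpha$ and no zeros. The invariant sections are spanned by a form $\varphi$ with simple poles and constant coefficients. It equals $dz/z$ on $P_0$, and its zeros in the smooth locus are fixed by $\iota$. Write $M^+\oplus M^-$ for the corresponding decomposition of $H^0(\omega_{\D/R})$.

\smallskip
\emph{Step 1: every dangling disc is $\iota$-invariant.} Suppose that some $P_j$ carries a \emph{pair} of dangling discs $b\neq\iota b$. By Lemma \ref{lem:zeros} it carries no others, and $c_b=3$. These discs contain no zero of $\varphi$, so triple poles on them come only from $M^-$.

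Let $\alpha,\beta$ be the links of $P_j$. Scale $\eta_\alpha$ and $\eta_\beta$ to have norm one at $b$ and to agree at one point of that disc. Their difference has norm $1/\rho_j<1$ at $b$, and its leading term has a triple pole. So for $\eta\in M^-$, the $\eta_\alpha$-term and the $\eta_\beta$-term of $\eta$ have norm at most $\rho_j$ at $b$. Equality holds exactly when the reduction of $\eta$ has a triple pole there.

At a kept point on the tree of any component, the leading terms of the two forms $\eta_\alpha,\eta_\beta$ are independent. So both terms of $\eta$ have norm at most one there. The same bound holds on all of $V_i$ if $i\in\{0,2\}$ and $P_i$ has no pair. Indeed, $V_0$ then lies on the tree. By $\gamma$-invariance, $V_2$ can only contain in addition two discs of equal radius about $0$ and $\infty$, and the values of $\eta_\alpha,\eta_\beta$ at these two points are independent.

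Choose $j$ with $\rho_j$ maximal, and choose $i\in\{0,2\}$ different from $j$. Let $\eta\in M^-$ have a triple pole at $b$. Let $\eta'$ be the sum of its terms over one of the two arcs of the ring between $P_j$ and $P_i$. Multiplying $\eta'$ by a scalar of norm $1/\rho_j$ gives an element of $M^-$. Its reduction $\lambda$ has only double poles, is supported on pairs of $P_j$ and $P_i$, and is nonzero on $b$.

Let $\xi_b$ be the invariant field that equals $t_b^2\partial_{t_b}$ on $b$ and vanishes outside $b\cup\iota b$. By fact (2), a combination $\xi$ of such fields descends to $C_0$ if the total residue of $\xi(f)\eta$ vanishes for all $\eta\in H^0(\omega_{C_0})$ and all functions $f$ near the singular locus. Only anti-invariant $f$ and $\eta$ can contribute. For these, the contribution of $\xi_b$ is $2f_b'(0)\eta_{b,-3}$, where $\eta_{b,-3}$ is the coefficient of the triple pole.

If $\lambda$ vanishes over $P_i$ for some choice of $\eta$, then $f_b'(0)=0$ for all anti-invariant $f$, and $\xi_b$ descends. Otherwise $P_i$ has a pair $b',\iota b'$, and every $\eta$ with a triple pole at $b$ has one at $b'$. Then the functionals $\eta_{b,-3}$ and $\eta_{b',-3}$ are proportional, while $\lambda$ gives a linear relation between $f_b'(0)$ and $f_{b'}'(0)$. So a nonzero combination of $\xi_b$ and $\xi_{b'}$ descends. Both cases are impossible.

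\smallskip
\emph{Step 2: $V_0$ and $V_2$ lie on the trees.} For $V_0$ this follows from Step 1. If it failed for $V_2$, there would be dangling discs about both $0$ and $\infty$, each with conductor exponent three. Anti-invariant forms have poles of even order on these. The generator of $M^+$ reduces to zero on them, because $\varphi$ has norm one on $V_0$ and smaller norm on the discs. So no form has a pole of order three there, a contradiction.

\smallskip
\emph{Step 3: a vector field.} By Step 1, every component of $C_0$ has a coordinate $Z=(z-a)/t^s$ with $a\in k$. The derivation $t\partial_t$, taken at constant $z$, acts on it as $-sZ\partial_Z$. This defines a vector field $\xi$ on the normalization of $C_0$. The derivation preserves $\OO_D$ away from $y'$. By fact (1), $\xi$ descends at every point of $C_0$ except possibly the limit of $y'$. Using $w$ in place of $z$ on $P_0$ gives a field $\xi'$ that descends at the limit of $y'$. It agrees with $\xi$ except over $P_0$.

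Now change the sign of $\xi$ on the arc of the ring from $P_2$ to $P_{-1}$, starting as follows. If the vertex of the tree of $P_2$ is kept, start there; the field $\xi$ vanishes on that component. If not, $V_2$ meets both legs leading to one of the links of $P_2$, and we start at the two nodes of that link. The kept points nearest to these nodes give transversal lines at their limits, on which the sign is irrelevant. In either case the new field still descends away from the limit of $y'$.

Finally, use $-\xi'$ on the point of $V_0$ nearest to $y'$, so that the field descends at the limit of $y'$ too. The set $V_0$ consists of points $|z|=|t|^s$ and is symmetric under $s\mapsto2-s$. If it is the single point $s=1$, then $-\xi'=\xi$ there. If it has several points, consecutive ones meet in nodes. So the field descends to $C_0$. It is nonzero on the point of $V_0$ nearest to $y$, where $s\geq1$. This is a contradiction.
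\end{proof}

\begin{corollary}\label{cor:noforbidden}
If $g\neq4$, then $\X$ contains no forbidden curve.
\end{corollary}

\begin{proof}
By the last two propositions, $\X$ contains the prism and the necklace. The prism deforms to a smooth curve of genus $g-2$ meeting a rational curve in three nodes. The necklace deforms to one meeting an elliptic curve in two nodes. So $\X$ contains the generic curves of both types.

Give either dual graph equal edge lengths, and take a general curve over it. Its stable limit lies in $\X$. By Lemma \ref{lem:general}, keeping only the vertex of genus $g-2$ gives the generic irreducible curve with a rational triple point, or with a tacnode. As $\X$ is separated, it contains neither of these. As it is open, it contains no curve of either type, and no curve that deforms to one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exclusion}]
Combine Corollary \ref{cor:noforbidden} with Lemmas \ref{lem:forbidden} and \ref{lem:dangling}.
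\end{proof}

\section{Crossing walls}\label{sec:walls}

A \emph{bridge} of a graph is a separating edge. The \emph{blocks} are the connected components that remain when all bridges are deleted.

\begin{definition}
A \emph{mild wall} is a graph of genus $g$ without weights that is trivalent except for one vertex $v$ of valence four, subject to two conditions. The vertex $v$ lies on a cycle. If the block of $v$ has genus at least two, then no path of bridges leads from $v$ to a block of genus one.
\end{definition}

\begin{lemma}\label{lem:link}
Any two trivalent graphs of genus $g$ are related by a sequence of moves, each of which contracts an edge to give a mild wall and then expands $v$ again.
\end{lemma}

\begin{proof}
Suppose that an edge joins a cycle to a vertex outside it. We can contract this edge and expand so that the new edge lies on the cycle. Call this \emph{absorbing} the vertex. Call a vertex \emph{free} if it lies on no cycle.

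First absorb free vertices into blocks of genus one for as long as possible. After this no block of genus one is adjacent to a free vertex. So absorbing the remaining free vertices into the other blocks uses only mild walls. Each remaining bridge now joins two blocks of positive genus, and we eliminate it by absorbing one of its ends. No bridge meets $v$ in this move or in any later one.

Continue to absorb vertices into a single cycle until it is Hamiltonian. The graph is then a chord diagram. A move along an edge of the cycle exchanges the ends of two adjacent chords, so all chord diagrams are related.
\end{proof}

\begin{proposition}\label{prop:wall}
Let $g\neq4$. Let $D\in\X$ be tame of type $\tau(\Gamma,V)$, where the graph of $\Gamma$ is trivalent without weights or is a mild wall. Then every specialization of $D$ in $\X$ is tame.
\end{proposition}

\begin{proof}
Realize the specialization by a model $\D$ with special fiber $C_0$. By Theorem \ref{thm:exclusion}, it suffices to exclude a point $x\in C_0$ with $g(x)\geq2$. All components of $D$ are rational. They have at most three special points, except that the component of $v$, if $v\in V$, has four. At most two of these four are active, since active branches of a tame curve are separating.

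\smallskip
\emph{The part of $D$ near $x$.} Let $A=\widehat{\OO}_{\D,x}$ and $U=\operatorname{Spec}A[1/t]$. The \emph{pieces} are the connected components of the normalization of $U$. Each corresponds to a connected component of the complement of the kept points in a component of $D$. Let $H$ be the bipartite graph of the pieces and the singular points of $U$, with an edge for each branch. As $D$ is tame, all edges at an elliptic point are bridges, and all but at most two edges at a rational point are bridges. Lemma \ref{lem:zeros} gives the following.
\begin{quote}
$(*)$ If a piece contains all the special points of its component, then the branches of $x$ that bound it are all dangling.
\end{quote}

Let $U'$ be a connected component of a partial normalization of $U$, and let $A'$ be the integral closure of $A$ in its ring of functions. Then $A'/t$ defines a singularity $x(U')$ formed from some branches of $x$. Each piece reduces to a rational point, and the quotient of the normalization of $A'$ by $A'$ is free over $R$. Comparing $\delta$-invariants, the genus of $x(U')$ is the first Betti number of the graph of $U'$ plus its number of elliptic points.

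Suppose that an ideal of colength at most two on $U'$ extends by zero to $U$. Intersecting it with $A'$ and reducing shows that $x(U')$ is attached along a subscheme of the same length. In particular, cutting an inactive bridge of $H$ expresses $x$ as a transversal union.

\smallskip
\emph{Two kinds of removable parts.} Let $N$ be a block of $H$ that contains a piece.

(i) \emph{The part beyond a bridge leaving $N$ is removable.} If the bridge is inactive, this part $U'$ is attached at one point, which we can move to a smooth point of $U'$. If the bridge is an active branch of an elliptic point $y$, let $U'$ consist of everything beyond $y$, with the other branches of $y$ glued transversally. It is attached along a point or a tangent vector at a rational point. The family $A'$ deforms $x(U')$ to $U'$, and the last assertion of Lemma \ref{lem:remove} then applies.

(ii) Call a piece of $N$ a \emph{bead} if its component has three special points, of which two give edges of $N$ at this piece and the third is an active branch on it. \emph{A bead, together with its elliptic point and everything beyond, is removable.} It is attached along the limit $Z$ of its two points in $N$. The sheaf $\omega_D$ has degree two on its component, so by $(*)$ and Lemma \ref{lem:zeros} at most two branches bound the bead. Remove the part beyond the elliptic point by (i), which does not affect $Z$. What remains has genus one and at most three branches. So it is a transversal union of plane singularities.

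\smallskip
\emph{Conclusion.} Let $e(N)$ be $b_1(N)$ plus the number of active branches on the pieces of $N$. Whenever removals leave a point of genus two, or a point of genus three that retains a dangling branch of $x$, Lemmas \ref{lem:remove} and \ref{lem:forbidden} show that $C_0$ is forbidden. This contradicts Corollary \ref{cor:noforbidden}.

Suppose first that $e(N)\leq1$ for all $N$. Cutting all inactive bridges expresses $x$ as a transversal union of points of genus at most one. At least two of them are elliptic. Removing all summands but two elliptic ones leaves genus two.

Now suppose that some $e(N)\geq2$. Removing everything beyond $N$ leaves genus $e(N)$, and removing a bead as well lowers the genus by one. Put $h=b_1(N)$.

If $h=0$, then $N$ is a single piece and $e(N)\leq3$. If $e(N)=3$, the piece contains all the special points of its component, so $(*)$ provides a dangling branch.

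If $h=1$, choose a piece of $N$ with an active branch, on the component of $v$ if possible. All other such pieces are beads, and we remove them. The remaining genus is two or three. If it is three, the chosen piece has four special points, and $(*)$ applies again.

If $h\geq2$, then no piece of $N$ on the component of $v$ has an active branch. For if one did, $v$ would lie in a block of $\Gamma$ of genus at least two, and a path of bridges would lead from $v$ to the core of an elliptic region. So removing all beads leaves a point $x^\circ$ of genus $h$. Singular points have valence two in $N$, so
\[
\sum_{\text{pieces }Q\in N}(\operatorname{val}_NQ-2)=2h-2 .
\]
By $(*)$, each piece of valence at least three has a dangling branch, except possibly for one piece of valence three on the component of $v$. At most one piece has valence four, and it cannot occur together with that exception. Hence $x^\circ$ retains at least $2h-3$ dangling branches of $x$. Lemmas \ref{lem:remove} and \ref{lem:dangling} give $2(2h-3)\leq3h-3$, so $h\leq3$. Thus $x^\circ$ has genus two, or has genus three and a dangling branch.
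\end{proof}

\section{Classification}

\subsection{Tame compactifications}

\begin{lemma}\label{lem:half}
For any modular compactification $\X$, the set $S(\X)$ satisfies (S1) and the uniqueness part of (S2). For a given $\Gamma$, a set $V$ with $\tau(\Gamma,V)\in S(\X)$ exists if and only if the limit in $\X$ of a general curve over $\Gamma$ is tame.
\end{lemma}

\begin{proof}
Condition (S1) follows from Lemma \ref{lem:subst}. If $\tau(\Gamma,V)\in S(\X)$, then $\X$ contains the generic curve of this type. By Lemma \ref{lem:general}, $V$ is then the set of kept points of the limit in $\X$ of a general curve over $\Gamma$. This gives uniqueness and one implication. Conversely, a tame limit has no dangling components, so it comes from a set $V\subset\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
Let $S$ be a complete system. The locus $\Mbar_g(S)$ is constructible and quasi-compact. By Lemma \ref{lem:subst} and (S1), it lies in $\V_g$ and is stable under deformation. So it is open. The valuative criterion for properness may be checked on families with smooth generic fiber. For these, (S2) and Lemma \ref{lem:general} give exactly one model with special fiber in $\Mbar_g(S)$. So $\Mbar_g(S)$ is a tame modular compactification, and it determines $S$.

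If $\X$ is tame, then $S(\X)$ is complete by Lemma \ref{lem:half}. The inclusion $\X\subseteq\Mbar_g(S(\X))$ is an open immersion of proper irreducible stacks, hence an equality.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call $\Gamma$ \emph{good} if a general curve over $\Gamma$ has a tame limit in $\X$. By Lemma \ref{lem:half}, this depends only on $\Gamma$, and we must show that every $\Gamma$ is good.

Subdivide each $\sigma_G$ as in Lemma \ref{lem:fan}. Faces of good cones are good, because tameness is preserved by deformation. Suppose that a cone of codimension one is good, and that its relative interior lies in the interior of $\sigma_G$ or of a facet given by a mild wall. By Proposition \ref{prop:wall}, the adjacent maximal cones are good. So if one maximal cone in $\sigma_G$ is good, then all of $\sigma_G$ is. The same then holds for every trivalent graph that shares a mild wall with $G$.

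The prism lies in $\X$ by Proposition \ref{prop:seed}, so the cone of its dual graph is good. By Lemma \ref{lem:link}, every $\Gamma$ is good. Thus $S(\X)$ is complete.

Since strata are irreducible, $\X$ contains a dense open subset of each stratum of $\Mbar_g(S(\X))$. Any complete system with this property is contained in $S(\X)$, and so equals it by properness and Theorem \ref{thm:tame}. Finally, by Theorem \ref{thm:exclusion}, $\X$ is tame exactly when it has no singularity of genus at least three.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
Let $\tau(\Gamma,V)\in S(\X)$. If $\Gamma$ has no bridge, then a region of genus $h$ with $m\geq2$ ends has cost at least $h+m/2$. So every region is an interval without vertices. If $\Gamma$ is the graph of $\Delta_i$ with $2\leq i\leq g/2$, both vertices have weight at least two and must lie in $V$. In both cases the type is nodal and admissible, so it is the stable type with graph $\Gamma$.

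Every plane curve singularity other than the four listed deforms to a ramphoid cusp. That has genus two, so Theorem \ref{thm:exclusion} excludes it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
On a curve of genus three with finite automorphism group, a point of genus three would have only dangling branches. So Theorem \ref{thm:exclusion} shows that every $\X$ is tame. Let $S=S(\X)$.

An elliptic point with more than one branch separates two subcurves of genus one. If one occurred, $S$ would contain the type of two elliptic curves meeting in a tacnode. This type arises from three different sets $V$ on the equilateral tripod with leaves of weight one, contradicting (S2). So every elliptic point is a cusp, and there are no bivalent components. By (S1) and (S2) for the graph of $\Delta_1$, a cusp cannot occur in $\X$ together with a genus one tail attached at a rational point.

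A rational point with at least three branches is a triple point. It either joins three tails of genus one, or joins one such tail to two points of another curve of genus one. Suppose that the second kind occurs. Then $\X$ has no cusps. Consider a cycle of two edges with a leaf of weight one attached to each vertex, with all lengths equal. Its set $V$ is symmetric, consists of vertices, and has no region of genus one. So it contains all four vertices. After smoothing the node of one tail we obtain a nodal type in $S$. Contracting its rational component gives the type of the triple point, contradicting (S2).

If $\X$ has a cusp, it therefore has neither elliptic tails nor triple points, and it lies in the pseudostable space. If $\X$ has a triple point, then by (S2) it has no rational component joining three tails of genus one, and it lies in the third space. Otherwise it lies in $\Mbar_3$. These three spaces are distinct modular compactifications by \cite[Theorem 1.9]{Smy13}, and each inclusion is an equality by properness.
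\end{proof}

\end{document}
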